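# A Riemann–Roch formula in singular Kähler reduction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Hirzebruch–Riemann–Roch formula on singular reductions of compact Kähler manifolds by arbitrary compact Lie groups. The formula is a sum over the strata of convergent curvature integrals for the reduced metric, and each integrand is determined by the slice representation. In particular, it computes the invariant part of the quantization on the singular reduced space itself.

## §0. Introduction and main results

Let $(M,\omega,J)$ be a compact Kähler manifold on which a compact Lie group $G$ acts holomorphically, with moment map $\mu:M\to\mathfrak g^*$. Let $E$ be a $G$-equivariant Hermitian holomorphic vector bundle over $M$. We make no regularity or freeness assumption on $\mu^{-1}(0)$. The reduction $M_G=\mu^{-1}(0)/G$ is a compact complex space, and the invariant holomorphic sections of $E$ form a coherent sheaf $E_G$ on it ([S], [HL]).

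The connected components of the orbit type sets in $M_G$ are called *strata*. Each stratum $S$ is a Kähler manifold for the reduced form $\omega_S$. In general this metric is incomplete and has unbounded curvature.

Let $z\in\mu^{-1}(0)$ lie over $S$, with isotropy group $H$. The orthogonal complement of $\mathfrak g_{\mathbf C}z$ in $T_zM$ splits as
$$N=TS\oplus W,\qquad W^H=0. \tag{0.1}$$
With $U=E_z$ we obtain a triple $\tau(S)=(H,W,U)$, whose isomorphism class depends only on $S$.

Now let $\tau=(H,W,U)$ be any triple consisting of a compact Lie group and two complex representations. Set
$$K_\tau=\mathrm{Aut}_H(W)\times\mathrm{Aut}_H(U).$$
Let $\Lambda(\tau)$ be the algebra of formal power series on the Lie algebra of $K_\tau$ which are invariant under the automorphisms of $\tau$ and under translation by the image of $\mathfrak h^H$. We call such a series *rational* if it has rational coefficients in the traces of powers on the multiplicity spaces.

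Locally on $S$, the spaces $N$ and $U$ form Hermitian holomorphic bundles with an action of $H$. Let $F_S$ be $\frac{\sqrt{-1}}{2\pi}$ times their Chern curvature. Every $\varphi\in\Lambda(H,N,U)$ gives a globally defined closed form $\varphi(F_S)$ on $S$ (see §1b). One example is the Todd form $\mathrm{Td}(S)$ of the reduced metric.

Our main result is the following.

**Theorem 0.1.** *To every triple $\tau=(H,W,U)$ with $W^H=0$ one can attach a rational series $\Theta_\tau\in\Lambda(\tau)$, depending only on the isomorphism class of $\tau$, such that for all $(M,\omega,J,G,\mu,E)$ as above,*
$$\sum_p(-1)^p\dim H^p(M_G,E_G)=\sum_S\int_S\mathrm{Td}(S)\,\Theta_{\tau(S)}(F_S). \tag{0.2}$$
*Each integral converges absolutely and is a rational number.*

Suppose that $L$ is an equivariant prequantum line bundle with moment map $\mu$. Then $H$ acts on $L_z$ by a character $\chi_S$ of finite order. Let $F_S^W$ denote the $W$-component of $F_S$.

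**Corollary 0.2.** *For every integer $k\geq1$,*
$$\sum_p(-1)^p\dim H^{0,p}(M,L^k)^G=\sum_S\int_Se^{k\omega_S}\,\mathrm{Td}(S)\,\Theta_{(H,W,\chi_S^k)}(F_S^W,0). \tag{0.3}$$

When $G$ acts freely on $\mu^{-1}(0)$, formula (0.3) combines Hirzebruch's theorem with the principle of Guillemin and Sternberg [GS] that quantization commutes with reduction. When the action there is locally free, (0.2) is Kawasaki's formula [Ka].

At a singular value, Zhang [Z] identified the dimensions of the groups $H^{0,p}(M,L)^G$ with those for a nearby regular reduction. Meinrenken and Sjamaar [MS] computed their alternating sum on such a reduction, and also on Kirwan's partial desingularization. Teleman [T] proved that
$$H^{0,p}(M,L^k)^G\simeq H^p(M_G,(L^k)_G),\qquad k\geq 1. \tag{0.4}$$
The theorem of Baum, Fulton and MacPherson [BFM] applies to the right side of (0.4), but it does not express the Todd class through the geometry of the strata.

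The problem of finding a Riemann–Roch formula on the singular reduction itself was raised by Sjamaar [S, pp. 124–126]. Delarue, Ioos and Ramacher [DIR] solved it for $G=S^1$ acting freely on the regular part of $\mu^{-1}(0)$, and left general groups open. Theorem 0.1 covers all compact groups, all singularities and all coefficient bundles in the Kähler case. The formula of [DIR] also holds on non-Kähler symplectic manifolds, which we do not treat.

The analytic part of the proof is the following regularity theorem for the reduced metric.

**Theorem 0.3.** *For every stratum $S$ there is a compact complex orbifold $\widetilde S$, with a generically finite holomorphic map onto the closure of $S$, on which all the forms $\varphi(F_S)$ extend smoothly. The integral $\int_S\varphi(F_S)$ is a characteristic number of $\widetilde S$ divided by the degree of this map.*

In particular, the Chern numbers of the incomplete metric on each stratum are finite and rational.

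The series $\Theta_\tau$ can be computed from classical invariant theory. Let $\mathrm{Mol}_\tau$ be the Molien series of $\tau$, that is, the character of $K_\tau$ on $(\mathbf C[W]\otimes U)^H$. It usually has a pole at the identity.

**Theorem 0.4.** *One has*
$$\Theta_\tau=\mathrm{Mol}_\tau-\sum_{\Sigma\neq\{0\}}\big\langle\mathrm{Td}(\Sigma)\,\Theta_{\tau(\Sigma)}\big\rangle_\Sigma . \tag{0.5}$$
*Here $\Sigma$ runs over the strata of the cone $W/\!\!/H^{\mathbf C}$, and the brackets are the equivariant integrals defined in §3a.*

The groups on the right of (0.5) are proper subgroups of $H$, so (0.5) determines $\Theta_\tau$ recursively. It also shows that all the poles on the right cancel. This is a nonabelian counterpart of the construction of Berline and Vergne [BV] for rational cones.

We use Kirwan's blow-ups [Ki], in the canonical form of [ER], as a tool in the proofs. Pairings on these blow-ups were studied in [JKKW]. The idea of extending tangent bundles by their limiting positions goes back to MacPherson [Ma].

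Section 1 contains the proof of Theorem 0.3. In Section 2 we construct $\Theta_\tau$ and prove Theorem 0.1 and Corollary 0.2. In Section 3 we prove Theorem 0.4 and compute some examples.

## §1. Curvature integrals over the strata

In a) and b) we set up the local models and define the forms $\varphi(F_S)$. In c) we recall Kirwan's blow-ups. In d) and e) we extend over them first the bundles and then their metrics. Theorem 0.3 is proved in f).

Bold letters $\mathbf G,\mathbf H$ denote complexifications, and $H^0$ is the identity component of $H$.

### a). Charts

**Definition 1.1.** *A $\mathbf G$-space is a complex $\mathbf G$-manifold $Y$, with an equivariant holomorphic vector bundle $E$ and an invariant holomorphic map $\pi$ onto a complex space $X$, such that every $x\in X$ has a neighborhood $O$ with*
$$\pi^{-1}(O)=\mathbf G\times_{\mathbf H}\Omega,\qquad E=\mathbf G\times_{\mathbf H}(\Omega\times U),\qquad O=\Omega/\!\!/\mathbf H. \tag{1.1}$$
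*Here $H\subset G$ is closed, $N$ and $U$ are representations of $H$, the set $\Omega\subset N$ is the preimage of a neighborhood of $0$ in $N/\!\!/\mathbf H$, and $x$ is the image of $0$.*

We call (1.1) a chart centered at $x$. Strata and their triples are defined for any $\mathbf G$-space. In (1.1) the stratum through $x$ is $\Omega\cap N^H$. Invariant direct image by $\pi$ is exact and preserves coherence, and we write $E_G=(\pi_*\mathcal O(E))^{\mathbf G}$.

By the holomorphic slice theorem ([S], [HL]), the set of semistable points of $M$ is a $\mathbf G$-space over $M_G$. The bundle is linearized on a slice by averaging a local trivialization. The closed orbits are those which meet $\mu^{-1}(0)$, and each meets it in one $G$-orbit.

### b). The forms $\varphi(F_S)$

Let $S\subset M_G$ be a stratum with group $H$, and let $\mathbf C_H$ be the centralizer of $H$ in $\mathbf G$. Locally on $S$, choose a holomorphic section $\sigma$ of $\pi$ with values in $Y^H$. Choose also a smooth map $g$ into $\mathbf C_H$ with $\mu(g\sigma)=0$. Its existence is the simplest case of Proposition 1.3 below.

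Consider the holomorphic $H$-bundles
$$\sigma^*TY/\mathfrak g_{\mathbf C}\sigma,\qquad \sigma^*E. \tag{1.2}$$
We give them metrics by transporting their fibers with $g$ to the points $g\sigma$. The $H$-invariant part of the first bundle is then $TS$ with the reduced metric. These are the bundles used to define $F_S$.

Any other section is locally of the form $nc\sigma$, where $n$ is a constant in the normalizer of $H$ in $G$ and $c$ is holomorphic with values in $\mathbf C_H$. This changes (1.2) by an isomorphism, twisted by an automorphism of $H$.

If both $z$ and $e^{i\zeta}z$ lie in $\mu^{-1}(0)$, then $\zeta\in\mathfrak g_z$. Hence, for fixed $\sigma$, any other choice of $g$ has the form
$$ke^{i\zeta}g,\qquad k\in G\cap\mathbf C_H,\quad \zeta\in\mathfrak h^H. \tag{1.3}$$
This changes the curvature by a $2$-form with values in $\mathfrak h^H_{\mathbf C}$. Therefore $\varphi(F_S)$ is globally defined for $\varphi\in\Lambda(H,N,U)$.

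### c). Kirwan's blow-ups

Let $Y$ be a $\mathbf G$-space whose isotropy groups have dimension at most $r$. Let $C$ be the set of points whose isotropy group has dimension $r$. It meets only the charts with $\dim H=r$. In such a chart write
$$N=N_0\oplus N_1,\qquad N_0=N^{H^0}.$$
Then $C$ is given by $N_0$, so it is a closed submanifold made of closed orbits.

Blow up $C$ and remove the strict transform of $\pi^{-1}(\pi(C))$. Call the result $Y'$ and its exceptional divisor $\mathcal E$, and pull $E$ back to $Y'$. In the chart, $N$ is replaced by
$$N_0\times\ell,\qquad \ell\to P=\mathbf P(N_1)^{ss}. \tag{1.4}$$
Here $\ell$ is the tautological line bundle. The set $P$, which may be empty, consists of the lines on which some homogeneous invariant $f$ of positive degree is nonzero. By Luna's slice theorem [L], $Y'$ is a $\mathbf G$-space. Its quotient $X'$ is projective over $X$, and $X'\to X$ is an isomorphism outside $\pi(C)$. We also write $\ell$ for the normal bundle of $\mathcal E$.

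Since $f$ is invariant, the identity component of the isotropy group of a point of $P$ acts trivially on the fiber of $\ell$. So the isotropy groups of $Y'$ have dimension less than $r$. Repeating the construction gives a canonical tower
$$Y=Y_r\leftarrow Y_{r-1}\leftarrow Y_{r-2}\leftarrow\cdots,$$
in which the isotropy groups of $Y_j$ have dimension at most $j$. We write $X_j$ for the quotient of $Y_j$ and $p:Y_j\to Y$ for the projection. The map $p$ takes closed orbits to closed orbits.

The later centers in $N_0\times\ell$ are the preimages of those in $P$. The same holds for the sets that are removed, because $\{f=1\}\subset\ell$ is finite over $\{f\neq0\}\subset P$. Thus the tower of $N_0\times\ell$ is obtained from the tower of $P$ by pulling back $\ell$ and multiplying by $N_0$.

Let $S$ be a stratum of $X$ with group $H$, and put $j=\dim H$. The stratum is not affected before stage $j$. Let $Y_S$ be a connected component of $Y_j^H$ whose generic point lies over $S$. All points of $Y_S$ have isotropy algebra $\mathfrak h_{\mathbf C}$.

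Choose a closed connected reductive subgroup $\mathbf Q\subset\mathbf C_H$ whose Lie algebra is complementary to $\mathfrak h^H_{\mathbf C}$. For any reductive $\mathbf H_1\subset\mathbf G$, the set $(\mathbf G/\mathbf H_1)^H$ is a finite union of closed $\mathbf C_H$-orbits. The charts therefore show that
$$\widetilde S=Y_S/\mathbf Q \tag{1.5}$$
is a complex orbifold which is finite over $X_j$. It is compact if $X$ is compact.

If we divide $Y_S$ instead by its stabilizer in the normalizer of $\mathbf H$, we obtain the normalization $\widehat S$ of the closure of $S$ in $X_j$. Let $d_S$ be the degree of $\widetilde S\to\widehat S$ in the orbifold sense.

### d). Extension of the bundles

**Lemma 1.2.** (i) *The pull-back of $TY$ to $Y_S$ has a holomorphic subbundle $\mathcal A$ which, at a generic point, is the tangent space to the orbit. We set $\mathcal N=TY/\mathcal A$.*

(ii) *Suppose $j<r$, and let $\mathcal N'$ be the bundle on $Y_S$ defined in the same way from $Y'$. The preimage $i:D\hookrightarrow Y_S$ of $\mathcal E$ is a smooth divisor, and there is an equivariant exact sequence*
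$$0\to\mathcal N'\to\mathcal N\to i_*(\mathcal V\otimes\ell)\to0. \tag{1.6}$$
*Here $\mathcal V$ is the quotient of the relative tangent bundle $T_{\mathcal E/C}$ by the subbundle generically tangent to the orbits of the isotropy groups of $C$. On $D$, the bundle $\mathcal N'$ has a filtration with graded pieces*
$$\mathcal V,\qquad TC/\mathfrak g_{\mathbf C},\qquad \ell. \tag{1.7}$$

*Proof.* We use induction on $r-j$. If $j=r$, the orbits have constant dimension along $Y_S$ and there is nothing to prove.

Let $j<r$, and let $\mathcal A'\subset TY'$ be given by the induction hypothesis. Away from $D$ we take $\mathcal A=\mathcal A'$. Near $D$ we work in a chart centered on $\pi(C)$, with group $H_1$. The directions $\mathfrak g_{\mathbf C}/\mathfrak h_{1,\mathbf C}$ form a subbundle of both $TY$ and $TY'$, so we may pass to the slice (1.4). By c), $Y_S$ is locally a line bundle over $D$, so $D$ is a smooth divisor.

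Where $f\neq0$, the kernel of $df$ is a complement in $N_1$ to the tautological line, and it depends only on the point of $P$. It defines a subbundle $\mathcal K\simeq TP$ of the tangent bundle of $\ell$. The differential of the blow-down map is then the natural inclusion
$$N_0\oplus\ell\oplus\mathcal K\longrightarrow N_0\oplus\ell\oplus\mathcal K(\mathcal E)=N. \tag{1.8}$$

The $\mathbf H_1$-orbits are tangent to $\mathcal K$, so $\mathcal A'\subset\mathcal K$. Hence $\mathcal A=\mathcal A'(D)$ is a subbundle of $N$, and
$$\mathcal N'=N_0\oplus\ell\oplus\mathcal K/\mathcal A',\qquad \mathcal N=N_0\oplus\ell\oplus(\mathcal K/\mathcal A')(D).$$
Under $\mathcal K\simeq TP$, the subbundle $\mathcal A'$ is generically the tangent space to the orbits in $P$. This gives (1.6) and (1.7). $\Box$

For a stratum of $X'$ which lies in the image of $\mathcal E$, the orbits are contained in $\mathcal E$. So the bundle $\mathcal N'$ of such a stratum also has a filtration (1.7).

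Let $\varphi\in\Lambda(H,N,U)$. The $H$-bundles $\mathcal N$ and $E$ define a $\mathbf C_H$-equivariant cohomology class $\varphi(\mathcal N,E)$ on $Y_S$. By translation invariance, it does not involve the characteristic classes of the central torus of $H$, so it comes from $\widetilde S$. By invariance under automorphisms, it comes from $\widehat S$. For compact $X$ we set
$$\langle\varphi\rangle_S=\int_{\widehat S}\varphi(\mathcal N,E)=\frac1{d_S}\int_{\widetilde S}\varphi(\mathcal N,E). \tag{1.9}$$
This number does not depend on the choices made, and it is rational if $\varphi$ is rational.

### e). Extension of the metrics

We return to the semistable set $Y$ of $M$.

**Proposition 1.3.** *Let $H\subset G$ be a closed subgroup of dimension $j$, and let $\sigma:B\to Y_j^H$ be a holomorphic map from a complex manifold. Then, locally on $B$, there is a smooth map $g$ into $\mathbf C_H$ such that $\mu(p(g\sigma))=0$.*

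*Proof.* Fix $b\in B$. The orbit of $\sigma(b)$ is closed, hence so is the orbit of $z=p(\sigma(b))$. Write the latter as $\mathbf Gz_0$ with $\mu(z_0)=0$.

Mostow's decomposition $\mathbf Gz_0\simeq G\times_{G_{z_0}}\mathfrak g_{z_0}^\perp$ is $G$-equivariant. It shows that the $H$-fixed point $z$ can be moved into $Gz_0$ by an element of $\exp(i\mathfrak g^H)$. So we may assume that $\mu(z)=0$.

Given an invariant function $\rho$, call a point *critical* if $d\rho$ vanishes there on the tangent space to the $\mathbf G$-orbit. Near $Gz$, the form $\omega$ has an invariant potential whose critical points are the zeros of $\mu$ [HHL]. It is therefore enough to prove the following statement, for all $G$ and all $\mathbf G$-spaces.

$(*)$ *Let $\rho$ be a smooth $G$-invariant strictly plurisubharmonic function near $Gz$, for which $z=p(\sigma(b))$ is critical. Then there is a smooth $\mathbf C_H$-valued map $g$ near $b$ such that $g(b)z=z$ and $p(g\sigma)$ is critical.*

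We use induction on the dimension of $H_1=G_z$.

*Step 1. Passage to a slice.* Take a chart $\mathbf G\times_{\mathbf H_1}\Omega$ at $z$, with $\Omega$ orthogonal to the orbit at $z$ for the metric of $\rho$. The component of $(\mathbf G/\mathbf H_1)^H$ through the base point is a $\mathbf C_H$-orbit. After multiplying $\sigma$ by a holomorphic $\mathbf C_H$-valued map, we may therefore assume that $\sigma$ takes values in the tower of $\Omega$.

On $\mathfrak h_1^\perp$, the function $\zeta\mapsto\rho(e^{i\zeta}z)$ has a nondegenerate minimum at $0$. So the equation $\partial_\zeta\rho(e^{i\zeta}n)=0$ has a smooth $H_1$-equivariant solution $\zeta(n)$ for $n\in\Omega$ near $0$. Set
$$\rho_1(n)=\rho(e^{i\zeta(n)}n).$$
Orthogonality of the slice gives $d\zeta(0)=0$. Thus $\rho_1$ and $\rho|_\Omega$ have the same Hessian at $0$, and $\rho_1$ is strictly plurisubharmonic near $0$.

The tangent space to the orbit at $e^{i\zeta(n)}n$ is spanned by the directions of $G$, of $\zeta$, and of $\mathbf H_1n$. Hence $e^{i\zeta(n)}n$ is critical for $\rho$ whenever $n$ is critical for $\rho_1$. If $n$ is fixed by $H$, then $e^{i\zeta(n)}\in\mathbf C_H$. It therefore suffices to prove $(*)$ for $(\Omega,\rho_1)$.

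If $\dim H_1=j$, then $H$-fixed points of $\Omega$ have finite orbits. They are all critical, and we are done. Assume from now on that $\dim H_1>j$.

*Step 2. The potential on the blow-up.* Write $n=(n_0,n_1)\in N_0\oplus N_1$, where $N_0=N^{H_1^0}$. Expand $\rho_1$ along $N_0$ as a formal series in $n_1$ and $\bar n_1$.

The terms of positive degree which are holomorphic in $n_1$ are $H_1^0$-invariant. They form a formal series in the generators of $\mathbf C[N_1]^{H_1^0}$, with coefficients smooth in $n_0$. By Borel's lemma, this is the Taylor series of a smooth function $h$ of $n_0$ and of these generators. After averaging, $h$ is $H_1$-invariant. It is constant on $\mathbf H_1^0$-orbits. Put
$$\lambda=\rho_1-\rho_1|_{N_0}-h-\bar h. \tag{1.10}$$
Then $\lambda$ and $\rho_1$ have the same critical points.

Each Taylor monomial of $\lambda$ contains both a factor $n_1$ and a factor $\bar n_1$. The quadratic part is a positive Hermitian form $q_{n_0}(n_1)$. So, if $s$ is a local equation of the exceptional divisor in (1.4), we have
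$$\lambda=|s|^2u,\qquad u\ \text{smooth and positive} \tag{1.11}$$
near that divisor.

*Step 3. The induction.* The image $z'$ of $\sigma(b)$ in (1.4) is a point $[y]\in P$ with closed orbit. As at the start of the proof, we move it by an element of $\mathbf H_1$ centralizing $H$, so that $y$ minimizes $q_0$ on its orbit. Choose a homogeneous invariant $f$ of degree $m>0$ with $f(y)\neq0$, and set
$$\rho'=\log\frac{\lambda}{|f|^{2/m}}+A\,(\lambda+|n_0|^2). \tag{1.12}$$
By (1.11), this is a smooth invariant function near $H_1z'$. The point $z'$ is critical for it.

At $z'$, the Levi form of $\lambda+|n_0|^2$ is semipositive with kernel $TP$. On $TP$, the Levi form of the first term of (1.12) is the Fubini–Study form of $q_0$. So $\rho'$ is strictly plurisubharmonic near $H_1z'$ when $A$ is large.

The isotropy group of $z'$ has smaller dimension than $H_1$. By induction, we can move $\sigma$ smoothly so that its image in (1.4) is critical for $\rho'$.

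Off the exceptional divisor, $f$ and $n_0$ are constant on $\mathbf H_1^0$-orbits, and $\log\lambda+A\lambda$ has positive derivative in $\lambda$. So a critical point of $\rho'$ there is critical for $\rho_1$. A point of the exceptional divisor maps to $N_0$, where every point is critical. This proves $(*)$. $\Box$

### f). Proof of Theorem 0.3

Take $\widetilde S$ as in (1.5). On an orbifold chart, choose a holomorphic lift $\sigma$ to $Y_S$ and a map $g$ as in Proposition 1.3.

The bundles $\mathcal N=TY/\mathcal A$ and $E$ carry smooth metrics on $Y_S$, induced from $M$. Transport by $g$ gives smooth metrics on $\sigma^*\mathcal N$ and $\sigma^*E$. Over $S$ these are the metrics of b). Hence $\varphi(F_S)$ extends smoothly to $\widetilde S$.

By (1.3) and continuity, two of these local metrics differ by the exponential of a function with values in $i\mathfrak h^H$. A partition of unity gives a global metric on $\widetilde S$ which differs from each of them in the same way. The extension of $\varphi(F_S)$ is the Chern–Weil form of that metric. Thus the integral converges absolutely, and
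$$\int_S\varphi(F_S)=\langle\varphi\rangle_S. \tag{1.13}$$
$\Box$

## §2. Proof of Theorem 0.1

In this section $Y$ is a $\mathbf G$-space with compact quotient $X$, and $r$, $C$, $Y'$ are as in §1c. In a) and b) we find how the Euler characteristic and the numbers (1.9) change from $Y$ to $Y'$. In c) we define $\Theta_\tau$ and show that the changes are integrals over the strata in $\pi(C)$. We conclude in d).

For a triple $\tau=(H,W,U)$ with $\dim H=r$ and $W^H=0$, we write
$$W=W_0\oplus W_1,\qquad W_0=W^{H^0},\qquad P=\mathbf P(W_1)^{ss}.$$
Elements of the Lie algebra of $K_\tau$ are written $(\xi,\eta)$.

### a). The Euler characteristic

Define a virtual representation of $\pi_0(H)\times K_\tau$ by
$$R_\tau=\sum_{n\geq0}\Big((\mathrm{Sym}^nW_1^*\otimes U)^{H^0}-\sum_a(-1)^aH^a(P,\ell^{-n}\otimes U)^{H^0}\Big). \tag{2.1}$$
The cohomology groups are those of coherent sheaves on the projective variety $P/\!\!/\mathbf H^0$. By Serre's theorem the $n$-th term vanishes for large $n$. Set
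$$\nu_\tau(\xi,\eta)=\frac1{|\pi_0(H)|}\sum_{\substack{h\in\pi_0(H)\\ W_0^h=0}}\frac{\mathrm{Tr}\big(h\,e^{(\xi,\eta)}\,|\,R_\tau\big)}{\det\big(1-h^{-1}e^{-\xi}\,|\,W_0\big)}. \tag{2.2}$$
This series lies in $\Lambda(\tau)$. It is rational, because the Galois group permutes the terms by $h\mapsto h^a$.

**Lemma 2.1.** *One has*
$$\chi(X,E_G)-\chi(X',E_G)=\sum_{S\subset\pi(C)}\langle\mathrm{Td}\cdot\nu_{\tau(S)}\rangle_S. \tag{2.3}$$

*Proof.* Let $I$ be the ideal of $C$. Filter $E_G$ on $X$ by the sheaves $(I^nE)_G$, and on $X'$ by the sheaves $E(-n\mathcal E)_G$.

Locally on $X$, the space $X'$ is the Proj of the finitely generated algebra $\bigoplus_n(I^n)_G$. The sheaf $E(-n\mathcal E)_G$ is associated with the $n$-th shift of the module $\bigoplus_m(I^mE)_G$. By Serre's theorem, its derived direct image on $X$ is $(I^nE)_G$ when $n$ is large.

The left side of (2.3) is therefore the sum over $n$ of the differences of the Euler characteristics of the graded pieces.

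The space $\pi(C)$ is a compact complex orbifold, possibly ineffective, with charts $N_0/\pi_0(H)$. The charts (1.1) and (1.4) show that the graded pieces on $X$, and the higher direct images of those on $X'$, are sheaves of sections of orbifold bundles on $\pi(C)$. Their fibers are the terms of (2.1). So the left side of (2.3) is the Euler characteristic of the virtual orbifold bundle with fibers $R_\tau$.

We apply Kawasaki's formula [Ka] to this bundle. A twisted sector is generically a finite covering of a stratum $S$. The elements $h\in\pi_0(H)$ which occur over $S$ are exactly those with $W_0^h=0$. Collecting the sectors over each stratum gives the right side of (2.3). $\Box$

### b). The characteristic numbers

The strata of $X'$ are of two kinds. Some lie in the image of $\mathcal E$, and we call them *exceptional*. The others correspond bijectively to the strata $S\not\subset\pi(C)$ of $X$. The stratum $S'$ corresponding to $S$ has the same triple as $S$ and the same orbifold $\widetilde S$.

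Let $\varphi\in\Lambda(H,N,U)$. On the divisor $D$ of Lemma 1.2, put $\mathcal N_0=TC/\mathfrak g_{\mathbf C}$ and
$$\psi(\varphi)=\frac{\varphi(\mathcal N_0+\ell+\mathcal V\otimes\ell,\;E)-\varphi(\mathcal N_0+\ell+\mathcal V,\;E)}{c_1(\ell)}. \tag{2.4}$$
The division is performed in the ring of power series in the Chern roots.

**Lemma 2.2.** *For $S\not\subset\pi(C)$,*
$$\langle\varphi\rangle_{S}-\langle\varphi\rangle_{S'}=\frac1{d_S}\int_{D/\mathbf Q}\psi(\varphi). \tag{2.5}$$

*Proof.* Let $c=c_1(\ell)$. The group $H$ acts trivially on $\ell|_D$. So (1.6) splits into sequences of multiplicity bundles, one for each irreducible representation $\kappa$ of $H$, and
$$\mathrm{ch}(\mathcal N_\kappa)-\mathrm{ch}(\mathcal N'_\kappa)=i_*\Big(\mathrm{ch}(\mathcal V_\kappa)\,\frac{e^c-1}{c}\Big).$$
In each degree, $\varphi$ is a polynomial in the components of these Chern characters and of those of $E$. We have $i_*\alpha\cdot i_*\beta=i_*(c\,\alpha\beta)$. Together with (1.7), this gives
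$$\varphi(\mathcal N,E)-\varphi(\mathcal N',E)=i_*\psi(\varphi).$$
Integration over $\widetilde S$ yields (2.5). $\Box$

### c). The series $\Theta_\tau$

We define $\Theta_\tau$ by induction on $\dim H$. Suppose that it is defined for groups of dimension less than $r$. For a stratum $S$ with such a group, set
$$\Phi_S=\mathrm{Td}\cdot\Theta_{\tau(S)}\in\Lambda(H,N,U), \tag{2.6}$$
where the Todd series is taken on $N^H$.

Let $\tau=(H,W,U)$ with $\dim H=r$ and $W^H=0$. We regard $W$, with the bundle $W\times U$, as an $\mathbf H$-space, and form $W'$ as in §1c. The connected group $K_\tau$ acts on the whole tower and preserves all strata. We need two finite sets:

- $\mathcal F_\tau$ is the set of strata of $W'/\!\!/\mathbf H$ which lie over the origin of $W/\!\!/\mathbf H$.
- $\mathcal S_\tau$ is the set of strata of $W/\!\!/\mathbf H$ whose group $H'$ satisfies $\dim H'<r$ and $W_0^{H'}=0$.

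For $F\in\mathcal F_\tau$, the orbifold $\widetilde F$ lies over the origin and is compact. For $\Sigma\in\mathcal S_\tau$, the same holds for the divisor $\widetilde D_\Sigma\subset\widetilde\Sigma$ of Lemma 1.2. Set
$$\beta_\tau=\sum_{F\in\mathcal F_\tau}\frac1{d_F}\int_{\widetilde F}\Phi_F,\qquad \gamma_\tau=\sum_{\Sigma\in\mathcal S_\tau}\frac1{d_\Sigma}\int_{\widetilde D_\Sigma}\psi(\Phi_\Sigma), \tag{2.7}$$
where the integrals are taken in $K_\tau$-equivariant cohomology.

These are rational invariant power series on the Lie algebra of $K_\tau$, and they depend only on the isomorphism class of $\tau$. They are invariant under translation by $\mathfrak h^H$. Indeed, an element of $\mathfrak h^H$ is the sum of an element of the Lie algebra of the group $\mathbf Q$ by which we divide and an element of $(\mathfrak h'_{\mathbf C})^{H'}$. The first acts trivially on the quotient, and the integrands are invariant under translation by the second. Thus $\beta_\tau,\gamma_\tau\in\Lambda(\tau)$.

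**Definition 2.3.** *We set*
$$\Theta_\tau=\nu_\tau+\beta_\tau-\gamma_\tau. \tag{2.8}$$

For $r=0$ only $\nu_\tau$ is present. By induction, for every scalar $a$,
$$\Theta_\tau(\xi,\eta+a\,\mathrm{Id})=e^a\,\Theta_\tau(\xi,\eta). \tag{2.9}$$

**Lemma 2.4.** *One has*
$$\sum_{S'\ \mathrm{exceptional}}\langle\Phi_{S'}\rangle_{S'}=\sum_{S_1\subset\pi(C)}\langle\mathrm{Td}\cdot\beta_{\tau(S_1)}\rangle_{S_1}, \tag{2.10}$$
$$\sum_{S\not\subset\pi(C)}\big(\langle\Phi_S\rangle_S-\langle\Phi_{S}\rangle_{S'}\big)=\sum_{S_1\subset\pi(C)}\langle\mathrm{Td}\cdot\gamma_{\tau(S_1)}\rangle_{S_1}. \tag{2.11}$$

*Proof.* By Lemma 2.2, the left side of (2.11) is a sum of integrals over the components of the divisors $D$. Each such component, and each exceptional stratum, has its generic point over a unique stratum $S_1\subset\pi(C)$. We fix $S_1$, with triple $\tau=(H,W,U)$, and collect the corresponding terms.

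Let $\mathcal P\to\widetilde S_1$ be the principal $K_\tau$-bundle of $H$-equivariant frames of the bundles with fibers $W$ and $U$. Along $Y_{S_1}$, the normal bundle of $C$ is associated with $W_1$. Hence $\mathcal E$ is the associated bundle with fiber $P$. Since the tower is canonical, the same holds at all later stages. We obtain compact orbifolds
$$\mathcal P\times_{K_\tau}\widetilde F\quad(F\in\mathcal F_\tau),\qquad \mathcal P\times_{K_\tau}\widetilde D_\Sigma\quad(\Sigma\in\mathcal S_\tau). \tag{2.12}$$
Those of the first kind map to the spaces $\widehat{S'}$ for exceptional $S'$. Those of the second kind map to the images of the divisors $D$ in the spaces $\widehat S$.

We compare degrees in a chart centered at a point of $S_1$. There the slice is the product of an open set $O\subset S_1$ with a neighborhood of $0$ in $W$, and the tower is the corresponding product.

The branches of exceptional strata with generic point over $S_1$ are exactly the products $O\times F$ with $F\in\mathcal F_\tau$. The branches of the strata $S\not\subset\pi(C)$ are given by the products $O\times\Sigma$. If $\Sigma$ has group $H'$, then the divisor of this branch projects onto the image of $O\times W_0^{H'}$. So it lies over $S_1$ exactly when $\Sigma\in\mathcal S_\tau$.

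It follows that the fundamental classes of (2.12), divided by $d_{S_1}d_F$ or by $d_{S_1}d_\Sigma$ and summed, push forward to exactly the cycles over which we have to integrate. The integrands are classes on the spaces $\widehat{S'}$ and on the images of the $D$, by the argument preceding (1.9). We may therefore compute the integrals on (2.12).

On (2.12), the bundles $\mathcal V$, $\ell$ and $E$ are associated with their counterparts on the fiber. The bundle $\mathcal N_0$ is the sum of $T\widetilde S_1$ and the bundle associated with $W_0$, and $H$ acts trivially on $T\widetilde S_1$. By (1.7) and (2.4), each integrand is the product of $\mathrm{Td}(T\widetilde S_1)$ with the class associated with the corresponding integrand of (2.7).

Integration along the fibers of (2.12) now gives (2.10) and (2.11). $\Box$

### d). Proofs of Theorem 0.1 and Corollary 0.2

We claim that for every $\mathbf G$-space with compact quotient,
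$$\chi(X,E_G)=\sum_S\langle\Phi_S\rangle_S. \tag{2.13}$$
We use induction on the bound $r$ for the dimensions of the isotropy groups. For $r=-1$ the space is empty.

The induction hypothesis applies to $Y'$. With Lemma 2.4, it gives
$$\chi(X',E_G)=\sum_{S\not\subset\pi(C)}\langle\Phi_S\rangle_S+\sum_{S\subset\pi(C)}\big\langle\mathrm{Td}\cdot(\beta_{\tau(S)}-\gamma_{\tau(S)})\big\rangle_S.$$
Adding (2.3) and using (2.8), we obtain (2.13). Theorem 0.1 follows from (2.13) and (1.13). $\Box$

Now take $E=L^k$. By Kostant's formula, $H^0$ acts trivially on $L_z$, and the $U$-component of $F_S$ is $k\omega_S$. Corollary 0.2 then follows from (0.2), (0.4) and (2.9). $\Box$

## §3. The local terms

In a) we prove Theorem 0.4. In b) we work out three examples.

### a). Proof of Theorem 0.4

We first give the terms of (0.5) a precise meaning. Let $\mathbf T$ be a maximal torus of $K_\tau$. It contains the scalars on $W$. Evaluate at $(t\,\mathrm{Id}+\xi,\eta)$, where $t$ is a new variable and $(\xi,\eta)$ lies in the Lie algebra of $\mathbf T$. Then
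$$\mathrm{Mol}_\tau=\sum_{m\geq0}e^{-mt}\,\mathrm{Tr}\big(e^{(\xi,\eta)}\,|\,(\mathrm{Sym}^mW^*\otimes U)^H\big). \tag{3.1}$$
The module of covariants is finitely generated. So, for large $m$, each Taylor coefficient of the $m$-th trace is a quasi-polynomial in $m$. Each Taylor coefficient of (3.1) is thus a rational function of $e^{-t}$, which we expand at $t=0$. In this way $\mathrm{Mol}_\tau$ becomes a power series in $(\xi,\eta)$ over $\mathbf Q((t))$.

For a stratum $\Sigma$ of $W/\!\!/\mathbf H$, the fixed locus of the scalars in $\widetilde\Sigma$ lies over the origin, so it is compact. We define $\langle\Phi_\Sigma\rangle_\Sigma$ as the $\mathbf T$-equivariant form of (1.9), computed by the localization formula for the scalars. It lies in the same ring. For $\Sigma=\{0\}$ it equals $\Theta_\tau$.

Suppose that a torus acts on $Y$ and $E$ and commutes with $\mathbf G$. Then all the filtrations, exact sequences and fiber bundles in §2 are equivariant. Using the equivariant form of Kawasaki's formula [V], we obtain (2.13) as an identity of power series on the Lie algebra of the torus.

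We apply this to the $\mathbf H$-space $\mathbf P(W\oplus\mathbf C)^{ss}$ and the bundle $\mathcal O(n)\otimes U$. We take $n$ large and divisible enough that $\mathcal O(n)$ descends to the quotient.

By Serre vanishing, the left side of (2.13) is the sum of the terms of (3.1) with $m\leq n$. For $n$ in a suitable arithmetic progression, it equals
$$\mathrm{Mol}_\tau+e^{-nt}b_1(n),$$
where each Taylor coefficient of $b_1$ in $(\xi,\eta)$ is a polynomial in $n$ over $\mathbf Q((t))$.

We localize the right side of (2.13) with respect to the scalars. The fixed components lie either over the origin of $W$ or over the hyperplane at infinity. Those over the origin contribute $\sum_\Sigma\langle\Phi_\Sigma\rangle_\Sigma$, because $\mathcal O(n)$ is equivariantly trivial on $W$. At infinity the scalars act on $\mathcal O(n)$ with weight $-n$. By (2.9), those components contribute $e^{-nt}b_2(n)$, with $b_2$ of the same form as $b_1$. Hence
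$$e^{nt}\Big(\mathrm{Mol}_\tau-\sum_\Sigma\langle\Phi_\Sigma\rangle_\Sigma\Big)=b_2(n)-b_1(n).$$

Fix a Taylor coefficient in $(\xi,\eta)$. A finite difference in $n$ of high order kills the right side. It multiplies the left side by a nonzero element of $\mathbf Q((t))$. So the bracket vanishes, and this is (0.5). $\Box$

### b). Examples

**Example 3.1.** If $H$ is finite, then $R_\tau=U$ and $\Theta_\tau=\nu_\tau$ is Kawasaki's integrand.

If $S$ is an open stratum, then $W/\!\!/\mathbf H$ is a point and $\Theta_\tau$ is the character of $(\mathbf C[W]\otimes U)^H$. When $\chi_S^k$ is trivial, the corresponding term of (0.3) is therefore $\int_Se^{k\omega_S}\mathrm{Td}(S)$.

**Example 3.2.** Let $H=S^1$ act on $W=\mathbf C^2$ with weights $(1,-1)$, and let $U$ be trivial. For $\xi=\mathrm{diag}(a,b)$, formula (0.5) reads
$$\Theta_\tau=\frac1{1-e^{-(a+b)}}-\frac12\cdot\frac1{1-e^{-(a+b)/2}}=\frac1{2\,(1+e^{-(a+b)/2})}.$$
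Its value at $0$ is $1/4$. This is half of the Gauss–Bonnet defect of a cone of angle $\pi$, which is the reduced metric in this case.

**Example 3.3.** Let $H=S^1$ act on $W=\mathbf C^4$ with weights $(1,1,-1,-1)$, and let $U$ be trivial. The quotient is the three-dimensional ordinary double point, which is not an orbifold. At $\xi=\eta=0$,
$$\mathrm{Mol}_\tau=\sum_{m\geq0}(m+1)^2e^{-2mt}=\frac1{4t^3}+\frac1{2t^2}+\frac1{2t}+\frac13+O(t).$$

There is one nonzero stratum $\Sigma$. The orbifold $\widetilde\Sigma$ is the total space of $\ell$ over $\mathbf P^1\times\mathbf P^1$, and the zero section has isotropy group $\{\pm1\}$. Let $x$ and $y$ be the two hyperplane classes. The equivariant Chern class of $\ell$ is $c=t-(x+y)/2$. By (1.8), the Chern roots of $\mathcal N$ are $c$, $c+2x$ and $c+2y$. Therefore
$$\langle\mathrm{Td}\rangle_\Sigma=\frac12\int_{\mathbf P^1\times\mathbf P^1}\frac{\mathrm{Td}(c)\,\mathrm{Td}(c+2x)\,\mathrm{Td}(c+2y)}{c}=\frac1{4t^3}+\frac1{2t^2}+\frac1{2t}+\frac{29}{96}+O(t).$$
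The poles cancel, and $\Theta_\tau(0)=1/32$.

Suppose that $\dim_{\mathbf C}M=4$, and that $S^1$ acts freely on $\mu^{-1}(0)$ except at $n$ fixed points of this type. Then (0.3) becomes
$$\sum_p(-1)^p\dim H^{0,p}(M,L^k)^{S^1}=\int_{M_G^{\rm reg}}e^{k\omega_G}\,\mathrm{Td}(M_G^{\rm reg})+\frac n{32},$$
where $\omega_G$ is the reduced Kähler form.
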